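\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\def\bR{\mathbf{R}}
\def\bC{\mathbf{C}}
\def\bZ{\mathbf{Z}}
\def\bQ{\mathbf{Q}}
\def\fkp{\mathfrak{p}}
\def\fko{\mathfrak{o}}
\def\fke{\mathfrak{e}}
\def\sM{\mathscr{M}}
\def\sZ{\mathscr{Z}}
\def\sY{\mathscr{Y}}
\def\Np{\mathrm{N}\fkp}
\def\low{\mathsf{L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\im}{Im}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}
\newtheorem*{theo*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remarque}{Remark}
\numberwithin{equation}{section}

\title{Counting the primes at which the Picard number\\ of a K3 surface jumps}
\author{Claude}
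\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A theorem of Shankar, Shankar, Tang and Tayou says that a K3 surface over a number field, with potentially good reduction everywhere, acquires new divisor classes modulo infinitely many primes. It gives no rate of growth for the number of these primes. We prove that at least $c(\log x/\log\log x)^{1/9}$ of them have norm at most~$x$. When the geometric Picard number~$\rho$ is even and at most~$16$, the exponent can be taken to be $2/(20-\rho)$. We deduce this from a statement about integral points of orthogonal Shimura varieties. The proof compares an asymptotic formula for the arithmetic intersection of such a point with the special divisors to an upper bound for the local intersections which is uniform in the prime.
\end{abstract}

\section*{Introduction}

Let $X$ be a K3 surface over a number field~$K$ and let $\rho$ be the Picard number of~$X_{\overline K}$. At a prime~$\fkp$ of good reduction, the geometric Picard number of the reduction is at least~$\rho$. We call $\fkp$ a \emph{jump prime} when it is larger, and we write $\pi_X(x)$ for the number of jump primes of norm at most~$x$. A.~N.~Shankar, A.~Shankar, Y.~Tang and S.~Tayou proved in~\cite{SSTT} that $\pi_X(x)$ tends to infinity if $X$ has potentially good reduction at every finite place. S.~Tayou later removed this hypothesis~\cite{Tayou}.

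Jump primes are sometimes plentiful. By the Tate conjecture, now a theorem for K3 surfaces over finite fields \cite{Charles13,MP,Maulik}, the geometric Picard number of a reduction is even. So almost every prime is a jump prime when $\rho$ is odd. When $\rho=20$, the surface has complex multiplication by an imaginary quadratic field, and almost every prime above a rational prime inert in that field is a jump prime. Other systematic sources of jumps are described in \cite{Charles14,CEJ}. In their absence the jump primes are rare: for $\rho=2$, the heuristics and computations of E.~Costa and Y.~Tschinkel~\cite{CT} suggest that $\pi_X(x)$ has the order of $\sqrt x/\log x$. To our knowledge, no general lower bound for the growth of $\pi_X(x)$ was known.

Our main result (Theorem~\ref{thK3}) provides one.

\begin{theo*}
Let $X$ be a K3 surface over a number field, with potentially good reduction at every finite place, and with even geometric Picard number $\rho\leqslant 18$. There is a real number $c>0$ such that, for all large~$x$,
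\begin{itemize}
\item if $\rho\leqslant 16$, then \[\pi_X(x)\geqslant c\left(\frac{\log x}{\log\log x}\right)^{2/(20-\rho)};\]
\item if $\rho=18$, then $\pi_X(x)\geqslant c\,\log x/(\log\log x)^3$.
\end{itemize}
\end{theo*}

Together with the cases recalled above, this gives $\pi_X(x)\gg(\log x/\log\log x)^{1/9}$ for every K3 surface with potentially good reduction everywhere. The theorem is thus a quantitative form of the main result of~\cite{SSTT}, in the same generality. It remains far from the predicted order of magnitude, and it does not cover the surfaces with bad reduction treated in~\cite{Tayou}.

\bigskip

The overall strategy is due to F.~Charles~\cite{Charles18}, and was developed in \cite{ST,SSTT}. The surface defines an integral point~$\sY$ of an orthogonal Shimura variety of dimension $b=20-\rho$. Let $I(m)$ be the sum, over all finite places, of the intersection numbers of $\sY$ with the $m$-th special divisor. One shows that $I(m)$ is often large, and that a given prime contributes little to it. From~\cite{SSTT} we also take the use of the lattices of special endomorphisms modulo powers of a prime, and the idea that an upper bound for $I(m)$ acts as a Liouville inequality for these lattices.

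In~\cite{SSTT} the prime is fixed, and the local estimate gains an unspecified factor tending to zero. To count primes we need an estimate which is uniform in the prime, and which gains a power. We prove that
\[\sum_{m\leqslant N}I(m)\sim c_0N^{1+b/2}\log N\]
with an explicit constant~$c_0$ (Theorem~\ref{asymptotic}). We then prove that, for $b\geqslant4$, any one prime contributes $O(N^{b/2}\log N)$ to this sum, apart from two terms which can be summed over the primes (Proposition~\ref{local}). Those terms come from lattices of rank $b+1$ and $b+2$, and they are controlled by a divisibility property of Gram determinants. Hence at least a constant times $N$ primes contribute, and all of them have norm at most $\exp(O(N^{b/2}\log N))$.

The article is organized as follows. Section~\ref{secdiv} recalls what we need about special divisors and Borcherds products. In Section~\ref{secseries} we place the numbers $I(m)$ in a non-holomorphic modular form, from which we obtain both the Liouville inequalities and the asymptotic formula. Section~\ref{seclocal} contains the local estimate, and Section~\ref{secss} a lemma on supersingular primes. The main theorem is proved in Section~\ref{secproof}.

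\bigskip

We fix some notation. For a number field~$K$, we denote by $d$ its degree, by $\fko_K$ its ring of integers and by $\sigma$ its $d$ complex embeddings. A maximal ideal $\fkp$ has norm~$\Np$, residue characteristic~$p$ and absolute ramification index~$e$. A point of the upper half-plane is written $\tau=u+iv$, and $q^m=\exp(2\pi im\tau)$.

Throughout, $b\geqslant2$ is an even integer. We set $k=1+b/2$ and, for $t\geqslant1$,
\[H(t)=t^{b/2}(\log 2t)^{\kappa},\qquad\text{where $\kappa=1$ if $b\geqslant4$ and $\kappa=2$ if $b=2$.}\]
Implied constants may depend on the Shimura variety, on~$K$ and on the point~$\sY$. \emph{They never depend on~$\fkp$.}

\section{Special divisors}\label{secdiv}

\subsection{Integral models}\label{models}

Let $L$ be a lattice with a $\bZ$-valued quadratic form~$Q$ of signature $(b,2)$. We assume that $L$ is maximal among such lattices in $V=L\otimes\bQ$. We write $[x,y]=Q(x+y)-Q(x)-Q(y)$, and $L^\vee$ for the dual lattice. Let $\sM$ be the integral model over~$\bZ$ of the $\mathrm{GSpin}$ Shimura variety attached to~$L$.

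By~\cite{Nikulin}, we can embed $L$ in an even unimodular lattice $L^\diamond$ of signature $(b^\diamond,2)$ for some~$b^\diamond$. Let $\Lambda_0$ be the orthogonal complement of~$L$. It is positive definite of rank $b^\diamond-b$. There is a finite morphism from $\sM$ to the model attached to~$L^\diamond$, and we denote by $A$ the pull-back of the Kuga--Satake abelian scheme of that model. We use the following facts, for which we refer to \cite[\S\S4.3--4.5]{AGHMP} and \cite[\S6]{HMP}. Here $S$ is a connected $\sM$-scheme.

\begin{enumerate}
\item The group $\End(A_S)$ contains the lattice of \emph{special endomorphisms}, which carries a positive definite $\bZ$-valued quadratic form~$Q$. An endomorphism is special as soon as it is so at one geometric point. This lattice contains~$\Lambda_0$, and we write $V(S)$ for the orthogonal complement of~$\Lambda_0$ in it.
\item There is a vector bundle of rank $b^\diamond+2$ on~$S$, with a perfect symmetric bilinear form and an isotropic line subbundle~$F^1$. Special endomorphisms have de Rham realizations in $(F^1)^\perp$, compatibly with the bilinear forms.
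\item For each prime~$\ell$, the representation~$V$ defines a lisse $\bQ_\ell$-sheaf $V_\ell$ of rank $b+2$ on $\sM[1/\ell]$, with a quadratic form. If $\ell$ is invertible on~$S$, then $V(S)$ maps isometrically to the sections of $V_\ell$ over~$S$.
\item For $\mu\in L^\vee/L$ and $m\in Q(\mu)+\bZ$ positive, there is a finite unramified morphism $\sZ(m,\mu)\to\sM$ which defines an effective Cartier divisor, and $\sZ(m,-\mu)\simeq\sZ(m,\mu)$. The stack $\sZ(m)=\sZ(m,0)$ classifies the elements $\lambda\in V(S)$ with $Q(\lambda)=m$.
\end{enumerate}

\subsection{Intersection numbers}

\begin{definition}
A point $\sY\in\sM(\fko_K)$ is \emph{general} if its generic fiber lies on none of the divisors $\sZ(m,\mu)$.
\end{definition}

We fix a general point~$\sY$. Let $i_\fkp(m,\mu)$ be the multiplicity at $\fkp$ of the pull-back of $\sZ(m,\mu)$ by~$\sY$, and set
\[I(m,\mu)=\sum_\fkp i_\fkp(m,\mu)\log\Np\geqslant0.\]
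We omit $\mu$ from the notation when it is zero, and we set $I(m,\mu)=0$ for $m\leqslant0$.

Let $R$ be the completed strict henselization of $\fko_K$ at~$\fkp$. For $j\geqslant1$, put
\[R_j=R/\fkp^jR,\qquad \Lambda_j=V(\Spec R_j).\]
By rigidity of endomorphisms, $\Lambda_1\supseteq\Lambda_2\supseteq\cdots$. These lattices have rank at most $b+2$ by Fact~3. The pull-back of $\sZ(m)$ to~$R$ is a disjoint union of proper closed subschemes of $\Spec R$, one for each $\lambda\in\Lambda_1$ with $Q(\lambda)=m$. Therefore $\bigcap_j\Lambda_j=0$ and
\begin{equation}\label{mult}
i_\fkp(m)=\sum_{j\geqslant1}\Card\{\lambda\in\Lambda_j\ |\ Q(\lambda)=m\}.
\end{equation}

At an embedding~$\sigma$, the point $\sY$ is given by a lattice $L_\sigma\subset V$ in the genus of~$L$, an identification $L_\sigma^\vee/L_\sigma=L^\vee/L$, and an oriented negative plane $z_\sigma\subset V\otimes\bR$. If $\lambda'$ is the orthogonal projection of a vector $\lambda$ on~$z_\sigma$, we set
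\[a(\lambda)=-Q(\lambda'),\qquad |\lambda|^2=Q(\lambda)+2a(\lambda),\]
leaving the dependence on $\sigma$ implicit. Then $|\cdot|$ is a Euclidean norm, and $\sqrt{a(\lambda)}=|\lambda'|$. Since $\sY$ is general, $a(\lambda)>0$ for every non-zero $\lambda\in L_\sigma^\vee$.

\subsection{Borcherds products}

Let $(\fke_\mu)$ be the standard basis of $\bC[L^\vee/L]$. Since $b$ is even, the Weil representation $\varrho$ on this space is a unitary representation of $\mathrm{SL}_2(\bZ)$. The matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ multiplies $\fke_\mu$ by $\exp(2\pi iQ(\mu))$, and
\begin{equation}\label{weil}
\varrho\begin{pmatrix}0&-1\\1&0\end{pmatrix}\fke_\mu=\frac{i^{1-b/2}}{\sqrt{|L^\vee/L|}}\sum_{\nu}\exp(-2\pi i[\mu,\nu])\,\fke_\nu .
\end{equation}
We say that a smooth function $F$ on the upper half-plane is \emph{modular of weight~$w$} if $F(\gamma\tau)=(r\tau+s)^w\varrho(\gamma)F(\tau)$ for every $\gamma\in\mathrm{SL}_2(\bZ)$ with bottom row $(r,s)$. The Siegel theta function
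\[\theta_\sigma(\tau)=v\sum_{\lambda\in L_\sigma^\vee}\exp(-4\pi va(\lambda))\,q^{Q(\lambda)}\fke_\lambda\]
is modular of weight $k-2$ \cite[\S4]{Bor98}.

Let $f=\sum c(m,\mu)q^m\fke_\mu$ be a weakly holomorphic modular form of weight $2-k$ for the dual of~$\varrho$. Write $\langle\cdot,\cdot\rangle$ for the standard bilinear pairing, and $\mathscr F_T$ for the standard fundamental domain truncated at height~$T$. The regularized theta lift of~$f$ takes at $\sY^\sigma$ the value
\[\Theta_\sigma(f)=\lim_{T\to\infty}\left(\int_{\mathscr F_T}\langle f,\theta_\sigma\rangle\frac{du\,dv}{v^2}-c(0,0)\log T\right).\]
We use the integral version of the theorem of R.~Borcherds~\cite{Bor98}, due to B.~Howard and K.~Madapusi Pera \cite[Theorem~A]{HMP}.

\begin{theo}\label{borcherds}
There is a Hermitian line bundle $\overline\omega$ on $\sM$ with the following property. Let $f$ have integral coefficients. After replacing $f$ by a positive integer multiple, there is a rational section $\psi(f)$ of $\omega^{\otimes c(0,0)}$ whose divisor is $\sum_{m>0,\,\mu}c(-m,\mu)\sZ(m,\mu)$, and such that $-\log\|\psi(f)\|^2$ is the regularized theta lift of~$f$.
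\end{theo}

Let $h$ be the arithmetic degree of $\sY^*\overline\omega$. Computing it with the section $\sY^*\psi(f)$, we find
\begin{equation}\label{product}
\sum_{m>0,\,\mu}c(-m,\mu)I(m,\mu)+\frac12\sum_\sigma\Theta_\sigma(f)=c(0,0)h.
\end{equation}
Both sides are linear in~$f$, and the forms with integral coefficients span the whole space~\cite{McGraw}. So \eqref{product} holds for every~$f$.

\section{A generating series}\label{secseries}

\subsection{Modularity}

For $t>0$, let $\beta(t)=\int_t^\infty\exp(-s)\,ds/s$. The function $\exp(t)\beta(t)$ is decreasing, and
\begin{equation}\label{beta}
\exp(-1)\log(1/t)\leqslant\beta(t)\leqslant\exp(-t)\log(1+1/t).
\end{equation}
For $m\in Q(\mu)+\bZ$, we set
\[g_\sigma(m,\mu;v)=\sum_{\substack{\lambda\in\mu+L_\sigma,\ \lambda\neq0\\ Q(\lambda)=m}}\beta(4\pi va(\lambda)).\]
This convergent series is the value at $\sY^\sigma$ of the Green function of S.~Kudla~\cite{Kudla}. The argument of this paragraph follows that of S.~Ehlen and S.~Sankaran~\cite{ES}; we give it in the form that we need. Let $\low=-2iv^2\partial/\partial\bar\tau$ be the lowering operator.

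\begin{lemme}\label{primitive}
For each~$\sigma$, there is a modular function $\Phi_\sigma$ of weight~$k$ with Fourier expansion
\[\Phi_\sigma(\tau)=-(\log v)\,\fke_0+\sum_{m,\mu}\big(\alpha_\sigma(m,\mu)+g_\sigma(m,\mu;v)\big)q^m\fke_\mu,\]
where the $\alpha_\sigma(m,\mu)$ are constants which vanish for $m$ sufficiently negative. Moreover, for every~$f$,
\[\Theta_\sigma(f)=-\sum_{m,\mu}c(-m,\mu)\alpha_\sigma(m,\mu).\]
\end{lemme}

\begin{proof}
For non-zero $\lambda\in L_\sigma^\vee$, put
\[\beta_\lambda(v)=\begin{cases}\beta(4\pi va(\lambda))&\text{if }Q(\lambda)\leqslant0,\\ \beta(4\pi va(\lambda))-\beta(4\pi a(\lambda))&\text{if }Q(\lambda)>0.\end{cases}\]
Let $v\geqslant1$. In the first case $a(\lambda)\geqslant|\lambda|^2/2$, and in the second $|\beta_\lambda(v)|\leqslant\exp(-4\pi a(\lambda))\log v$. In both cases $|\beta_\lambda(v)q^{Q(\lambda)}|\ll(1+\log v)\exp(-2\pi|\lambda|^2)$. The series
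\[P=-(\log v)\,\fke_0+\sum_{\lambda\neq0}\beta_\lambda(v)q^{Q(\lambda)}\fke_\lambda\]
therefore converges for $v>1$, as do its derivatives, and $\low P=-\theta_\sigma$.

Multiply $P$ by a smooth function of~$v$ equal to $0$ for $v\leqslant2$ and to $1$ for $v\geqslant3$, and extend the product to a modular function $P_0$ of weight~$k$. Then $\theta_\sigma+\low P_0$ vanishes for $v\geqslant3$. On a compact Riemann surface, the first cohomology group of a vector bundle vanishes after twisting by a large effective divisor. Apply this to a modular curve of sufficiently high level and to a multiple of its cusps, and average over the covering group. By Dolbeault's theorem, we obtain a modular function $P_1$ of weight~$k$ with $\low P_1=-\theta_\sigma-\low P_0$, which is holomorphic for $v>3$ and meromorphic at the cusp.

Set $\Phi_\sigma=P_0+P_1$. The equation $\low\Phi_\sigma=-\theta_\sigma$ determines each Fourier coefficient of $\Phi_\sigma$ up to an additive constant, and gives the stated expansion. For $m<0$, the constants $\alpha_\sigma(m,\mu)$ are the coefficients of $P_1$ at the cusp.

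The form $\langle f,\Phi_\sigma\rangle d\tau$ is invariant, and its differential is $\langle f,\theta_\sigma\rangle v^{-2}du\wedge dv$. By Stokes' formula,
\begin{align*}
\int_{\mathscr F_T}\langle f,\theta_\sigma\rangle\frac{du\,dv}{v^2}&=-\int_{-1/2}^{1/2}\langle f,\Phi_\sigma\rangle(u+iT)\,du\\
&=c(0,0)\log T-\sum_{m,\mu}c(-m,\mu)\big(\alpha_\sigma(m,\mu)+g_\sigma(m,\mu;T)\big).
\end{align*}
The vectors $\lambda$ which occur in the last sum have $Q(\lambda)$ bounded above, so $a(\lambda)\geqslant|\lambda|^2/2-O(1)$. Their coefficients $c(-Q(\lambda),\lambda)$ are at most $\exp(O(|\lambda|))$ in absolute value. By dominated convergence, the terms involving $g_\sigma$ tend to~$0$ as $T\to\infty$.
\end{proof}

\begin{prop}\label{modular}
The series
\[F(\tau)=-\Big(h+\frac d2\log v\Big)\fke_0+\sum_{m,\mu}\Big(I(m,\mu)+\frac12\sum_\sigma g_\sigma(m,\mu;v)\Big)q^m\fke_\mu\]
converges absolutely and is modular of weight~$k$. For $v\geqslant\sqrt3/2$, we have
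\begin{equation}\label{cusp}
F(\tau)=-\frac d2(\log v)\,\fke_0+O(1).
\end{equation}
\end{prop}

\begin{proof}
Consider the formal Laurent series
\[B=-h\,\fke_0+\sum_{m,\mu}\Big(I(m,\mu)-\frac12\sum_\sigma\alpha_\sigma(m,\mu)\Big)q^m\fke_\mu.\]
It is invariant under $\mu\mapsto-\mu$. By \eqref{product} and Lemma~\ref{primitive}, the constant term of $\langle f,B\rangle$ vanishes for every~$f$.

Let $\Delta$ be the cusp form of weight~$12$, and choose $n$ such that $\Delta^nB$ has no negative exponent. The constant term of $\langle f',\Delta^nB\rangle$ vanishes for every weakly holomorphic form $f'$ of weight $2-k-12n$ for the dual of~$\varrho$. By Borcherds' modularity criterion \cite[Theorem~3.1]{Bor99}, this implies that $\Delta^nB$ is a holomorphic modular form of weight $k+12n$.

Hence $B$ is modular of weight~$k$, and so is $F=B+\frac12\sum_\sigma\Phi_\sigma$. As $F$ is smooth, its Fourier series converges absolutely. The numbers $I(m,\mu)\exp(-2\pi mv)$ and
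\[\beta(4\pi va(\lambda))\exp(-2\pi vQ(\lambda))=\beta(4\pi va(\lambda))\exp(4\pi va(\lambda))\exp(-2\pi v|\lambda|^2)\]
are non-negative and non-increasing in~$v$. For $v\geqslant\sqrt3/2$, their sum is bounded by its value at $\sqrt3/2$, which gives~\eqref{cusp}.
\end{proof}

\subsection{Liouville inequalities}

Bounds of the following kind were obtained in \cite{SSTT} from the explicit formula for Bruinier's Green functions. Here they follow from positivity and the classical estimate for Fourier coefficients.

\begin{prop}\label{liouville}
For every positive integer~$m$, we have $I(m)\ll H(m)$. For every $\lambda\in L_\sigma$ with $Q(\lambda)=m$, we have $\log^+(1/a(\lambda))\ll H(m)$.
\end{prop}

\begin{proof}
Let $v\leqslant1/2$. Choose $\gamma$, with bottom row $(r,s)$ and $r\geqslant0$, which maps $\tau$ into the standard fundamental domain. Since $\im\gamma\tau\geqslant\sqrt3/2>v$, we have $r\geqslant1$ and $\im\gamma\tau\leqslant1/(r^2v)$. In particular $r\leqslant2v^{-1/2}$. By~\eqref{cusp}, $\|F(\tau)\|\ll|r\tau+s|^{-k}\log(1/v)$. Summing over all possible pairs $(r,s)$, we obtain
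\[\int_0^1\|F(u+iv)\|\,du\ll\log\frac1v\sum_{1\leqslant r\leqslant2v^{-1/2}}r^{1-k}\int_{\bR}\frac{du}{|u+iv|^k}\ll v^{1-k}\Big(\log\frac1v\Big)^\kappa.\]
Take $v=1/(2m)$ and extract the coefficient of $q^m\fke_0$. This gives
\[I(m)+\frac12\sum_\sigma\sum_{\lambda\in L_\sigma,\ Q(\lambda)=m}\beta(2\pi a(\lambda)/m)\ll H(m).\]
All terms are non-negative, and both assertions follow, the second one by~\eqref{beta}.
\end{proof}

\subsection{The asymptotic formula}

\begin{lemme}\label{arch}
For each~$\sigma$ and every real number $M\geqslant2$,
\[S(M)=\sum_{\lambda\in L_\sigma,\ 0<|\lambda|^2\leqslant M}\log\Big(1+\frac M{a(\lambda)}\Big)\ll M^k.\]
\end{lemme}

\begin{proof}
Let $E_s$ be the set of non-zero $\lambda\in L_\sigma$ with $|\lambda|^2\leqslant M$ and $a(\lambda)\leqslant s$. The lattice has rank $2k$, and $a(\lambda)\leqslant|\lambda|^2$. Thus
\[S(M)\leqslant O(M^k)+\int_0^M\Card E_s\,\frac{ds}s.\]
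The set $E_s$ lies in the product of a ball of radius $\sqrt M$ in $z_\sigma^\perp$ and a disk of radius $\sqrt s$ in~$z_\sigma$. Hence $\Card E_s\ll M^{b/2}(1+s)$. Put $s_0=\eta M^{-b}$, where $\eta>0$ is a small constant. The integral over $[s_0,M]$ is $O(M^k)$.

Now let $s\leqslant s_0$ and $t=\log(1/s)$, and assume $E_s$ non-empty. Since $z_\sigma^\perp$ has dimension~$b$, the exterior product of any $b+1$ vectors of $E_s$ has norm $O(M^{b/2}\sqrt s)$. It belongs to a fixed lattice, so it is zero if $\eta$ is small enough. Thus $E_s$ spans a space of dimension at most~$b$.

Let $\delta\leqslant\sqrt M$ be the least distance between two distinct points of $E_s\cup\{0\}$, and let $\lambda$ be a difference of length~$\delta$. We have $a(\lambda)\leqslant4s$ and $\delta\gg1$. For $\eta$ small, it follows that $0<Q(\lambda)\leqslant\delta^2$, and Proposition~\ref{liouville} gives $t\ll\delta^b(\log2M)^\kappa$. Therefore $t\ll H(M)$, and by packing
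\[\Card E_s\ll(\sqrt M/\delta)^b\ll H(M)/t.\]
The integral over $[0,s_0]$ is thus $O(H(M)\log M)$, which is $O(M^k)$.
\end{proof}

\begin{theo}\label{asymptotic}
As $N$ tends to infinity,
\[\sum_{m\leqslant N}I(m)\sim\frac{d\,(2\pi)^k}{2\,k!\sqrt{|L^\vee/L|}}\,N^k\log N.\]
\end{theo}

\begin{proof}
We compute the component of $F(i/N)$ along $\fke_0$ in two ways. By modularity,
\[F(i/N)=(iN)^k\varrho\begin{pmatrix}0&-1\\1&0\end{pmatrix}F(iN).\]
We have $i^k\,i^{1-b/2}=-1$. By \eqref{weil} and~\eqref{cusp}, the component is therefore
\begin{equation}\label{laplace}
\frac d{2\sqrt{|L^\vee/L|}}\,N^k\log N+O(N^k).
\end{equation}
On the other hand, by~\eqref{beta} and Lemma~\ref{arch}, the terms of the Fourier expansion which come from an embedding~$\sigma$ contribute at most
\[\sum_{\lambda\in L_\sigma,\ \lambda\neq0}\exp\Big(-\frac{2\pi|\lambda|^2}N\Big)\log\Big(1+\frac N{a(\lambda)}\Big)\leqslant\sum_{n\geqslant1}\exp(-2\pi(n-1))S(nN)\ll N^k.\]
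Hence $\sum_mI(m)\exp(-2\pi m/N)$ is also given by~\eqref{laplace}. Since $I(m)\geqslant0$, Karamata's Tauberian theorem \cite[XIII.5]{Feller} concludes the proof.
\end{proof}

\section{Lattices of special endomorphisms}\label{seclocal}

In this section we consider one prime~$\fkp$ and its lattices~$\Lambda_j$.

\subsection{Gram determinants}

The next lemma says that more than $b$ independent special endomorphisms can exist modulo $\fkp^j$ only if their Gram determinant is large. For $b=2$, much finer results of this kind are due to B.~Gross and K.~Keating~\cite{GK}.

\begin{lemme}\label{gram}
Let $r>b$, and let $\lambda_1,\dots,\lambda_r\in\Lambda_j$ be linearly independent. Then
\[\det\big([\lambda_s,\lambda_t]\big)_{s,t}\gg p^{(r-b)j/e}.\]
\end{lemme}

\begin{proof}
Add a basis of $\Lambda_0$ to these vectors. The Gram matrix $\Gamma$ of the resulting family has size $b^\diamond+r-b$. Its determinant is a positive integer, equal to the determinant in the statement times that of~$\Lambda_0$.

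By Fact~2 of Paragraph~\ref{models}, the image of $\Gamma$ over $R_j$ is the Gram matrix of a family of elements of $(F^1)^\perp/F^1$. This is a free $R_j$-module of rank~$b^\diamond$. So $\Gamma=\Gamma_1+\Gamma_2$ over~$R$, where $\Gamma_1$ has rank at most $b^\diamond$ and the entries of $\Gamma_2$ lie in $\fkp^jR$. Expand $\det\Gamma$ by multilinearity in the columns. A term can be non-zero only if it uses at least $r-b$ columns of~$\Gamma_2$. Hence the integer $\det\Gamma$ lies in $\fkp^{(r-b)j}$, and it is at least $p^{(r-b)j/e}$.
\end{proof}

\subsection{Lifting}

The following consequence of Grothendieck--Messing theory is close to the one used in \cite[\S7]{SSTT}.

\begin{lemme}\label{lifting}
Let $\Lambda$ be a non-zero sublattice of $\Lambda_{e+1}$, and let $j_0$ be the largest integer such that $\Lambda\subseteq\Lambda_{j_0}$. Then $[\Lambda:\Lambda\cap\Lambda_j]\geqslant p^{(j-j_0)/e}$ for every $j\geqslant j_0$.
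\end{lemme}

\begin{proof}
For non-zero $\lambda\in\Lambda_1$, let $\nu(\lambda)$ be the largest $n$ with $\lambda\in\Lambda_n$. We claim that $\nu(p\lambda)=\nu(\lambda)+e$ whenever $n=\nu(\lambda)>e$.

The kernel of $R_{2n}\to R_n$ has square zero, and we give it the trivial divided powers. An endomorphism $x$ of $A_{R_n}$ then acts on the first de Rham cohomology module of~$A_{R_{2n}}$. It induces a map $o(x)$ from the Hodge submodule to the quotient by that submodule, which is additive in~$x$. For $n\leqslant n'\leqslant2n$, the endomorphism $x$ lifts to $R_{n'}$ if and only if $o(x)$ vanishes modulo $\fkp^{n'}$ \cite[Chapter~V]{Messing}. By Fact~1, a lift of an element of $\Lambda_n$ belongs to~$\Lambda_{n'}$.

The least valuation of an entry of $o(\lambda)$ is therefore exactly~$n$. That of $o(p\lambda)$ is $n+e$, which is less than~$2n$. This proves the claim.

Choose $\lambda\in\Lambda$ with $\nu(\lambda)=j_0$. Then $\nu(p^s\lambda)=j_0+se$ for all $s\geqslant0$. The order of $\lambda$ in $\Lambda/(\Lambda\cap\Lambda_j)$ is thus $p^{\lceil(j-j_0)/e\rceil}$.
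\end{proof}

\subsection{The contribution of one prime}

For $N\geqslant2$, set $C_\fkp(N)=\sum_{m\leqslant N}i_\fkp(m)\log\Np$.

\begin{prop}\label{local}
We have
\[C_\fkp(N)\ll H(N)+N^{k-1/2}\,\frac{\log p}{p^{1/(2e)}}+\epsilon_\fkp(N)\,N^k\,\frac{\log p}{p^{1/e}},\]
where $\epsilon_\fkp(N)\in\{0,1\}$. Moreover, $\epsilon_\fkp(N)=1$ implies that $\Lambda_1$ has rank $b+2$ and that $p^{1/e}\ll N^k$.
\end{prop}

\begin{proof}
Let $n_j$ be the number of non-zero $\lambda\in\Lambda_j$ with $Q(\lambda)\leqslant N$. By~\eqref{mult},
\[C_\fkp(N)=\log\Np\sum_jn_j.\]
We consider only those $j$ for which $n_j>0$. Let $\Lambda'_j$ be the lattice generated by these $n_j$ vectors. Let $r_j$ be its rank, $D_j$ its covolume, and $m_j\leqslant N$ the least non-zero value of~$Q$ on it. All the successive minima of $\Lambda_j'$ are at most~$\sqrt N$, and their product is comparable to $D_j$ by Minkowski's second theorem. Hence
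\begin{equation}\label{count}
m_j^{r_j/2}\ll D_j\ll N^{r_j/2},\qquad n_j\ll N^{r_j/2}/D_j.
\end{equation}
If a vector $\lambda\in\Lambda_j$ has $0<Q(\lambda)=m\leqslant N$, then $i_\fkp(m)\geqslant j$ by~\eqref{mult}. Proposition~\ref{liouville} then gives
\begin{equation}\label{short}
j\log\Np\ll m^{b/2}(\log2N)^\kappa.
\end{equation}
Put $J=H(N)/\log\Np$. Taking $m=m_j$ in~\eqref{short}, we obtain
\begin{equation}\label{J}
1\leqslant(N/m_j)^{b/2}\ll J/j.
\end{equation}
In particular $j\ll J$. We split the sum according to the value of~$r_j$.

\smallskip
\emph{Rank at most $b-1$.} By \eqref{count} and~\eqref{J}, $n_j\ll(N/m_j)^{(b-1)/2}\ll(J/j)^{1-1/b}$. The sum of these bounds over $1\leqslant j\ll J$ is $O(J)$. These indices contribute $O(H(N))$.

\smallskip
\emph{Rank $b$.} Here $n_j\ll J/j$. As $e\leqslant d$, the indices $j\leqslant e$ contribute $O(H(N))$. Suppose that there are indices $j>e$ with $r_j=b$, and let $j_1$ be the smallest. Apply Lemma~\ref{lifting} to $\Lambda=\Lambda'_{j_1}$, which defines an integer $j_0\geqslant j_1$. A shortest vector of $\Lambda$ lies in~$\Lambda_{j_0}$. By \eqref{short} and~\eqref{count},
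\[j_0\log\Np\ll D_{j_1}(\log2N)^\kappa,\qquad\text{that is,}\qquad N^{b/2}/D_{j_1}\ll J/j_0.\]
If $j\geqslant j_1$ and $r_j=b$, then $\Lambda'_j$ has finite index in $\Lambda\cap\Lambda_j$. Therefore $D_j\geqslant D_{j_1}$, and $D_j\geqslant D_{j_1}p^{(j-j_0)/e}$ if $j>j_0$. The sum of the $n_j$ over these indices is thus
\[\ll\frac J{j_0}\Big(j_0+\sum_{s\geqslant1}p^{-s/e}\Big)\ll J.\]
They also contribute $O(H(N))$.

\smallskip
\emph{Rank $b+1$.} Lemma~\ref{gram} gives $D_j\gg p^{j/(2e)}$, so $n_j\ll N^{k-1/2}p^{-j/(2e)}$. Summing over $j$ and using $\log\Np\leqslant d\log p$, we get the second term of the statement.

\smallskip
\emph{Rank $b+2$.} Let $\epsilon_\fkp(N)$ be $1$ if this case occurs and $0$ otherwise. Lemma~\ref{gram} gives $D_j\gg p^{j/e}$, so $n_j\ll N^kp^{-j/e}$, and we get the third term. Finally $p^{1/e}\ll D_j\ll N^k$ by~\eqref{count}.
\end{proof}

\section{Supersingular primes}\label{secss}

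Fix a prime number~$\ell$. The fiber of $V_\ell$ at $\sY$ is a representation of $\Gal(\overline\bQ/K)$ unramified outside~$\ell$. We denote it again by~$V_\ell$.

\begin{definition}
A prime $\fkp\nmid\ell$ is \emph{exceptional} if at least one eigenvalue of its Frobenius on $V_\ell$ is a root of unity. It is \emph{supersingular} if all the eigenvalues are roots of unity.
\end{definition}

The elements of $\Lambda_1$ are endomorphisms of an abelian variety over a finite field, so they are fixed by a power of Frobenius. By Fact~3, a prime $\fkp\nmid\ell$ is exceptional if $\Lambda_1\neq0$, and supersingular if $\Lambda_1$ has rank~$b+2$.

The last term of Proposition~\ref{local} involves $p$ and not~$\Np$. We must therefore take account of supersingular primes of every residue degree.

\begin{lemme}\label{density}
Assume that $K$ is Galois over~$\bQ$. The set $\Sigma$ of rational primes which lie below a supersingular prime of $K$ has a natural density.
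\end{lemme}

\begin{proof}
There are only finitely many roots of unity of degree at most $b+2$ over~$\bQ_\ell$. Let $n$ be a common multiple of their orders. Let $G$ be the image of $\Gal(\overline\bQ/\bQ)$ in the representation induced from~$V_\ell$. It is a compact $\ell$-adic Lie group. The induced space is a direct sum of $d$ blocks, on which $\Gal(\overline\bQ/K)$ acts by the conjugates of~$V_\ell$. For every $g\in G$, the element $g^d$ preserves each block.

Let $Z$ be the set of $g\in G$ such that $g^{dn}$ is unipotent on at least one block. It is stable under conjugation. A prime $p\neq\ell$ unramified in~$K$ belongs to $\Sigma$ if and only if its Frobenius class lies in~$Z$. The set $Z$ is a finite union of zero sets of polynomial maps on~$G$, so its boundary has Haar measure zero. By the Chebotarev theorem for infinite extensions, $\Sigma$ has density equal to the measure of~$Z$ (see \cite[Chapters~5 and~6]{Serre}).
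\end{proof}

\section{Proof of the main theorem}\label{secproof}

\subsection{Statement for Shimura varieties}

\begin{theo}\label{thShimura}
Let $b\geqslant2$ be even, let $L$ be a maximal lattice of signature $(b,2)$, and let $\sY\in\sM(\fko_K)$ be a general point. For large~$x$, the number of exceptional primes of norm at most~$x$ is
\[\gg\Big(\frac{\log x}{\log\log x}\Big)^{2/b}\quad\text{if }b\geqslant4,\qquad\gg\frac{\log x}{(\log\log x)^3}\quad\text{if }b=2.\]
\end{theo}

We may replace $K$ by a finite extension~$K'$. Indeed, a prime of $K'$ is exceptional if and only if the prime below it is. The latter has no larger norm, and at most $[K':K]$ primes lie above it. From now on we assume that $K$ is Galois over~$\bQ$.

\subsection{Counting the primes}

\begin{proof}[Proof of Theorem~\ref{thShimura}]
We use Lemma~\ref{density}. Suppose first that $\Sigma$ has positive density. Supersingular primes are exceptional and $\Np\leqslant p^d$. There are thus $\gg x^{1/d}/\log x$ exceptional primes of norm at most~$x$, and we are done.

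Suppose now that $\Sigma$ has density zero. By partial summation,
\begin{equation}\label{mertens}
\sum_{p\in\Sigma,\ p\leqslant y}\frac{\log p}p=o(\log y).
\end{equation}
Let $\mathscr P$ be the finite set of primes $\fkp\nmid\ell$ with $e=1$ and $C_\fkp(N)>0$, and let $P$ be its cardinality. All these primes are exceptional. The primes which are ramified or divide $\ell$ are finite in number, and Proposition~\ref{local} shows that they contribute $O(N^k)$ to $\sum_{m\leqslant N}I(m)$.

If the primes of $\mathscr P$ are ordered by residue characteristic, the $t$-th one has $p\geqslant t/d$. Hence
\[\sum_{\fkp\in\mathscr P}\frac{\log p}{\sqrt p}\ll\sqrt P\log(2+P).\]
If $\fkp\in\mathscr P$ and $\epsilon_\fkp(N)=1$, then $p\in\Sigma$ and $p\ll N^k$. We sum Proposition~\ref{local} over $\mathscr P$, and use \eqref{mertens} and Theorem~\ref{asymptotic}. This gives
\[N^k\log N\ll P\,N^{k-1}(\log N)^\kappa+N^{k-1/2}\sqrt P\log(2+P)+o(N^k\log N).\]
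If $P\leqslant\eta N(\log N)^{1-\kappa}$ with $0<\eta<1$, the right-hand side is at most a constant times $(\eta+\sqrt\eta+o(1))N^k\log N$. This is impossible when $\eta$ is small and $N$ is large. Therefore, for all large~$N$,
\begin{equation}\label{many}
P\gg N(\log N)^{1-\kappa}.
\end{equation}

Each $\fkp\in\mathscr P$ satisfies $\log\Np\leqslant I(m)$ for some $m\leqslant N$. By Proposition~\ref{liouville}, $\log\Np\leqslant CH(N)$ for a constant~$C$. Given a large~$x$, define $N$ by $CH(N)=\log x$. Then every prime of $\mathscr P$ has norm at most~$x$, and $N$ has the order of $(\log x/(\log\log x)^\kappa)^{2/b}$. The theorem follows from~\eqref{many}.
\end{proof}

\subsection{K3 surfaces}

\begin{theo}\label{thK3}
Let $X$ be a K3 surface over a number field~$K$, with potentially good reduction at every finite place, and with even geometric Picard number $\rho\leqslant18$. For large~$x$,
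\[\pi_X(x)\gg\Big(\frac{\log x}{\log\log x}\Big)^{2/(20-\rho)}\quad\text{if }\rho\leqslant16,\qquad\pi_X(x)\gg\frac{\log x}{(\log\log x)^3}\quad\text{if }\rho=18.\]
\end{theo}

\begin{proof}
As before, we may replace $K$ by a finite extension. We first attach an integral point to~$X$, as in \cite[\S9]{SSTT}. Embed $K$ in~$\bC$, and let $T\subset H^2(X(\bC),\bZ(1))$ be the transcendental lattice. The form $Q(x)=-\frac12x\cdot x$ on~$T$ has signature $(b,2)$, with $b=20-\rho$. Let $L$ be a maximal lattice containing~$T$. The Hodge structure of $T$ defines a complex point $y$ of~$\sM$. It lies on no special divisor, since $T$ contains no non-zero Hodge class.

The period map for polarized K3 surfaces is defined over~$\bQ$ and is compatible with the $\ell$-adic sheaves \cite{Rizov,MP}. Fix two prime numbers. After a finite extension of~$K$, the point $y$ is defined over~$K$, and for $\ell$ either of these primes we have an isomorphism of Galois representations
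\begin{equation}\label{KS}
H^2_{\text{\'et}}(X_{\overline K},\bQ_\ell(1))\simeq\big(\mathrm{NS}(X_{\overline K})\otimes\bQ_\ell\big)\oplus V_\ell.
\end{equation}

Consider a finite place, and choose $\ell$ different from its residue characteristic. By hypothesis, inertia acts on $V_\ell$ through a finite group. It acts on the Tate module of $A_y$ through $\mathrm{GSpin}(V_\ell)$, which is an extension of $\mathrm{SO}(V_\ell)$ by the scalars. This action is also quasi-unipotent, so it is finite. Thus $A_y$ has potentially good reduction everywhere. By the extension property of the integral models, after a further finite extension $y$ extends to a general point $\sY\in\sM(\fko_K)$.

Let $\fkp\nmid2\ell$ be an exceptional prime at which $X$ has good reduction. By~\eqref{KS}, some power of Frobenius fixes a subspace of dimension at least $\rho+1$ in $H^2_{\text{\'et}}(X_{\overline K},\bQ_\ell(1))$. By the Tate conjecture for K3 surfaces in odd characteristic \cite{MP}, this subspace is spanned by divisor classes of the geometric reduction. So $\fkp$ is a jump prime, and Theorem~\ref{thShimura} applies.
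\end{proof}

\begin{remarque}
For $b\geqslant4$, the bound \eqref{many} is the one we would get if each $I(m)$ were accounted for by a single prime with $\log\Np$ of the order of $m^{b/2}\log m$. Nothing in our estimates excludes this. A better exponent would require information on how the intersection of $\sY$ with one special divisor is distributed among the primes.
\end{remarque}

\end{document}
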